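\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\inv}{^{-1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Bn}{\mathfrak{B}_n}
\newcommand{\St}{\mathrm{St}}
\newcommand{\llangle}{\langle\langle}
\newcommand{\rrangle}{\rangle\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{The Membership Problem for Free Burnside Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $m\geq 2$ and all sufficiently large odd $n$ the free Burnside group $B(m,n)$ has a finitely generated subgroup with unsolvable membership problem. This follows from a Rips construction inside $B(m,n)$, valid for all odd $n\geq 557$: every group which is finitely presented in the variety of exponent $n$ is the quotient of a finitely generated subgroup of $B(m,n)$ by a finitely generated normal subgroup. The main tool is the computation of canonical forms by turns due to Atkarskaya, Rips and Tent, which we apply to paths in labelled graphs.
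\end{abstract}

\maketitle

\section{Introduction}

In 1921 Nielsen showed how to decide whether an element of a free group lies in a given finitely generated subgroup \cite{Ni}. The same question for an arbitrary group is called its \emph{membership problem}, or generalized word problem. It can be unsolvable in groups whose word problem is very easy. Mihailova proved this in 1958 for the direct product of two nonabelian free groups \cite{Mi}, and Rips in 1982 for certain small cancellation groups \cite{Ri}. Rips showed that every finitely presented group is the quotient of a small cancellation group by a normal subgroup which is finitely generated as a group.

For the free Burnside group
\[
B(m,n)=F_m/\llangle W^n\colon W\in F_m\rrangle
\]
of large odd exponent, Novikov and Adian solved the word problem and the conjugacy problem in 1968; Adian's book \cite{Ad} covers all odd $n\geq 665$. In 1976 \v{S}irvanjan proved that $B(2,n)$ contains free Burnside groups of all finite ranks \cite{Si}. Unsolvable problems were later found in proper quotients of these groups. Kharlampovich constructed groups with unsolvable word problem which are finitely presented in the variety $\Bn$ of groups of exponent $n$, for certain composite $n$ \cite{Kh}. In 2020 Ol'shanskii obtained such groups for all sufficiently large odd $n$ from his version of Higman's embedding theorem for $\Bn$ \cite{Ol}.

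As far as we know, the membership problem for $B(m,n)$ itself has remained open. The normal subgroups provided by \cite{Kh} and \cite{Ol} are normal closures of finite sets, and there is no reason for them to be finitely generated. Mihailova's construction is not available, since abelian subgroups of $B(m,n)$ are cyclic \cite{Ad}. The construction of Rips imposes new relations, whereas in $B(m,n)$ we have to manage with $n$-th powers.

We show that the membership problem in $B(m,n)$ is unsolvable for all $m\geq 2$ and all sufficiently large odd $n$, even for a fixed subgroup. In fact the $n$-th powers already suffice to carry out a Rips construction \emph{inside} $B(m,n)$. For odd $n\geq 557$ and any group $Q$ which is finitely presented in $\Bn$ we obtain an exact sequence
\[
1\longrightarrow N\longrightarrow K\longrightarrow Q\longrightarrow 1
\]
in which $N$ and $K$ are finitely generated subgroups of $B(m,n)$.

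Our starting point is the work of Atkarskaya, Rips and Tent \cite{ART}. They compute a canonical form for the elements of $B(m,n)$ by a sequence of \emph{turns}, each of which replaces a long periodic subword by the other side of the corresponding relator. Moves of this kind go back to Novikov and Adian, and Coulon proved that they detect the trivial element for large odd exponents \cite{Co}. What matters for us is that a relator $a^n$ is applied only where several periods of $a$ are already present. So suppose that in a labelled graph every path reading a cube $a^3$ continues to a closed path reading $a^n$. Then the whole computation of the canonical form of a path takes place within the graph. This yields a criterion for the largest quotient of exponent $n$ of the fundamental group of a $2$-complex to embed into a free Burnside group (Section~\ref{sec:turns}).

In Section~\ref{sec:complex} we apply the criterion to a finite complex $P_\Lambda$ of $2n$-gons, all of whose vertex links are a given graph $\Lambda$ of girth at least $5$. Its edges can be labelled so that each polygon reads an $n$-th power, while a reduced word of length at least two can be read in two different places only along a polygon. In Sections~\ref{sec:patterns} and~\ref{sec:kernel} we choose $\Lambda$, depending on $Q$, and construct a map onto $Q$ with finitely generated kernel.

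Besides the work already mentioned, the proof draws on several familiar ideas. Folded graphs are due to Stallings \cite{St}. The complexes $P_\Lambda$ are finite quotients of Davis complexes of Coxeter groups, and their labelling is modelled on the labelling of edges by hyperplanes in the work of Haglund and Wise, which also contains a Rips construction \cite{HW}. Finite generation of a kernel is deduced from connectivity of subgraphs of links, as in the Morse theory of Bestvina and Brady \cite{BB}. Jankiewicz and Wise applied that theory to maps from finite index subgroups of Coxeter groups to $\Z$ \cite{JW}.

The bound $557$ enters only through Theorem~\ref{thm:turns}. For unsolvability we need in addition Ol'shanskii's group, and this is the only reason why we have no explicit bound on the exponent there. We do not treat even exponents.

\section{The set-up}\label{sec:setup}

A group has \emph{exponent $n$} if it satisfies the law $x^n=1$. For a group $G$ we write $G^n$ for the subgroup generated by all $n$-th powers. For a finite alphabet $Y$ we put $B(Y,n)=F(Y)/F(Y)^n$, so that $B(Y,n)\cong B(|Y|,n)$. A group is \emph{finitely presented in $\Bn$} if it is the quotient of some $B(Y,n)$ by the normal closure of a finite set.

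Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n$ be a sufficiently large odd number and $m\geq 2$. Then $B(m,n)$ has a finitely generated subgroup $N$ such that no algorithm decides whether a given word represents an element of $N$.
\end{theorem}

We deduce it in Section~\ref{sec:completion} from

\begin{theorem}\label{thm:rips}
Let $n\geq 557$ be odd, let $m\geq 2$, and let $Q$ be finitely presented in $\Bn$. Then there are finitely generated subgroups $N\trianglelefteq K\leq B(m,n)$ with $K/N\cong Q$.
\end{theorem}

From now on $n\geq 557$ is a fixed odd number. A \emph{word} over $Y$ is a finite sequence of letters from $Y\cup Y\inv$, not necessarily reduced. A \emph{cancellation} deletes a subword $yy\inv$ or $y\inv y$.

\begin{definition}[folded graphs]
A \emph{$Y$-graph} is a directed graph, possibly infinite, whose edges are labelled by elements of $Y$. Paths may traverse edges in both directions, and an edge with label $y$ traversed backwards reads $y\inv$. The graph is \emph{folded} if no two edges with the same label have the same initial vertex or the same terminal vertex.

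A word $W$ is \emph{readable at} a vertex $z$ if it is the label of a path starting at $z$. In a folded graph this path is unique, and we denote its endpoint by $z\cdot W$.
\end{definition}

\begin{remark}\label{rem:cancel}
In a folded graph a path reading $yy\inv$ or $y\inv y$ goes along an edge and back. So if $W$ is readable at $z$ and $W'$ arises from $W$ by a cancellation, then $W'$ is readable at $z$ and $z\cdot W'=z\cdot W$.
\end{remark}

\section{Turns in labelled graphs}\label{sec:turns}

\subsection{Turns}

\begin{definition}[turns]
A \emph{turn} is a transformation of words
\[
La^3R\longmapsto La^{3-n}R,
\]
where $a$ is a nonempty cyclically reduced word.
\end{definition}

The next statement is all that we use from \cite{ART}. Note that insertions of $yy\inv$ are not permitted.

\begin{theorem}[Atkarskaya, Rips, Tent]\label{thm:turns}
Let $Y$ be finite with $|Y|\geq 2$. Every word representing $1$ in $B(Y,n)$ can be transformed into the empty word by finitely many turns and cancellations.
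\end{theorem}

Since the result is not phrased like this in \cite{ART}, we explain how to read it off. There, $\mathrm{can}_0$ is free reduction. For $r\geq 1$ the word $\mathrm{can}_r(W)$ is obtained from $\mathrm{can}_{r-1}(W)$ by finitely many \emph{turns of rank $r$}, that is, transformations
\[
La^ka_1R\longmapsto \mathrm{can}_{r-1}(L\cdot a^{-n}\cdot a^ka_1\cdot R),
\]
where $a$ is cyclically reduced and $a_1$ is a prefix of $a$. First come the turns which produce a semicanonical form, where the turned subword has more than $n/2$ periods. Then come the turns which select the winner sides. These are applied to the members of a stable sequence, which have at least $\tau+1=16$ periods when they are turned. Thus always $k\geq 3$, and by induction on $r$ the word $\mathrm{can}_r(W)$ arises from $W$ by turns in our sense and cancellations. Finally, it is shown in the last section of \cite{ART} that the sequence $\mathrm{can}_r(W)$ stabilizes and that its limit depends only on the element of $B(Y,n)$ represented by $W$. For the trivial element this limit is the empty word.

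\subsection{An embedding criterion}

In this subsection $Y$ is finite and $|Y|\geq 2$.

\begin{definition}[closed graphs]
A folded $Y$-graph is \emph{closed under turns} if the following holds for every vertex $z$ and every nonempty cyclically reduced word $a$: if $a^3$ is readable at $z$, then $a^n$ is readable at $z$ and $z\cdot a^n=z$.
\end{definition}

\begin{lemma}\label{lem:closed}
In a graph which is closed under turns, every path whose label represents $1$ in $B(Y,n)$ is closed.
\end{lemma}

\begin{proof}
Suppose that $La^3R$ is readable at $z$, and put $z'=z\cdot L$. Then $a^n$ labels a closed path at $z'$. Following this path backwards, we see that $a^{3-n}$ is readable at $z'$ and ends at $z'\cdot a^3$. So a turn preserves readability at $z$ as well as the endpoint. The same is true for cancellations by Remark~\ref{rem:cancel}. Now apply Theorem~\ref{thm:turns}.
\end{proof}

\begin{proposition}\label{prop:criterion}
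Let $P$ be a connected $2$-complex whose $1$-skeleton $\Gamma$ is a folded $Y$-graph, and put $G=\pi_1(P)$. Assume the following.
\begin{enumerate}
\item The boundary label of every $2$-cell is an $n$-th power.
\item If $a$ is nonempty and cyclically reduced and $a^3$ is readable at $z$, then either $z\cdot a=z$, or $a^n$ labels a closed path at $z$ which is null-homotopic in $P$.
\end{enumerate}
Then the labelling induces an embedding of $G/G^n$ into $B(Y,n)$.
\end{proposition}

\begin{proof}
By (1), reading the labels of closed paths defines a homomorphism $G\to B(Y,n)$, and it factors through $G/G^n$. Let $\widehat\Gamma$ be the covering of $\Gamma$ corresponding to the kernel of $\pi_1(\Gamma)\to G/G^n$, with the induced labels. It is folded. Null-homotopic closed paths of $P$ and $n$-th powers of closed paths lift to closed paths in $\widehat\Gamma$. Hence $\widehat\Gamma$ is closed under turns by (2).

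If a closed path in $\Gamma$ has trivial label in $B(Y,n)$, then its lifts to $\widehat\Gamma$ are closed by Lemma~\ref{lem:closed}. So the path is trivial in $G/G^n$.
\end{proof}

As a first application we recover the finite rank case of \v{S}irvanjan's theorem \cite{Si}, which we need in our range of exponents.

\begin{corollary}\label{cor:ranks}
For all $k\geq 1$ and $m\geq 2$ the group $B(k,n)$ embeds into $B(m,n)$.
\end{corollary}

\begin{proof}
Let $r\geq 2$ and let $W$ be a positive cube-free word in $y_1,\dots,y_{r-1}$. Let $\Gamma$ be a segment reading $W$, with a loop labelled $y_r$ attached at each vertex. This graph is folded, and its fundamental group is free of rank $|W|+1$.

Suppose that $a^3$ is readable at $z$ and $z\cdot a\neq z$. Delete the letters $y_r^{\pm1}$ from $a$ and reduce. The resulting word $b$ labels the part of the segment from $z$ to $z\cdot a$, so it is nonempty and either positive or negative. Hence $b^3$ is reduced. As it is readable in the segment, it is a subword of $W^{\pm1}$, a contradiction.

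So Proposition~\ref{prop:criterion} applies to $P=\Gamma$, and $B(|W|+1,n)$ embeds into $B(r,n)$. The word $W=y_1^2$ gives an embedding of $B(3,n)$ into $B(2,n)$. Since there are arbitrarily long cube-free words in two letters \cite{Th}, every $B(k,n)$ embeds into $B(3,n)$. Finally, $B(2,n)$ is a retract of $B(m,n)$.
\end{proof}

\section{Polygonal complexes in free Burnside groups}\label{sec:complex}

Let $\Lambda$ be a finite simple graph with at least two vertices and without cycles of length $3$ or $4$. We call its vertices \emph{colours}. Let $A$ be the free $\Z/n$-module with a basis $(c_i)$ indexed by the colours. Let $A_0$ and $A_1$ be the sets of elements of $A$ with coordinate sum $0$ and $1$, respectively.

\begin{definition}[the complex $P_\Lambda$]
The vertices of $P_\Lambda$ are the elements of $A_0$, called \emph{sources}, and the elements of $A_1$, called \emph{sinks}. For every $\alpha\in A_0$ and every colour $i$ there is an edge $(\alpha,i)$ of colour $i$ from $\alpha$ to $\alpha+c_i$.

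If $i,j$ are adjacent in $\Lambda$ and $\delta=c_i-c_j$, then the edges of colours $i$ and $j$ form disjoint cycles
\begin{equation}\label{eq:cell}
(\alpha,j)\inv(\alpha,i)\,(\alpha+\delta,j)\inv(\alpha+\delta,i)\cdots
(\alpha+(n-1)\delta,j)\inv(\alpha+(n-1)\delta,i)
\end{equation}
of length $2n$. We attach one $2$-cell to each of these cycles and call it an \emph{$\{i,j\}$-cell}.
\end{definition}

\begin{remark}\label{rem:complex}
Every vertex is incident with exactly one edge of each colour, and it lies on exactly one $\{i,j\}$-cell for each edge $\{i,j\}$ of $\Lambda$. Translations by elements of $A_0$ are colour preserving automorphisms. The complex is finite, and it is connected because the differences $c_i-c_j$, for arbitrary colours $i,j$, generate $A_0$.
\end{remark}

The colours themselves are too coarse to serve as labels, since then every alternating word would be readable. We therefore refine them. Let $\St(i)$ be the set consisting of $i$ and its neighbours in $\Lambda$, and let $U_i$ be the subgroup of those elements of $A_0$ whose support lies in $\St(i)$. We give the edge $(\alpha,i)$ the label
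\[
(i,\ \alpha+U_i),
\]
and we let $Y$ be the finite set of all these labels. A label determines the colour, so the $1$-skeleton of $P_\Lambda$ is a folded $Y$-graph.

\begin{lemma}\label{lem:stars}
Let $i\neq j$ and $0\neq\beta\in U_i\cap U_j$. Then $i$ and $j$ are adjacent and the support of $\beta$ is $\{i,j\}$.
\end{lemma}

\begin{proof}
The support of $\beta$ lies in $\St(i)\cap\St(j)$, and it has at least two elements since $\beta$ has coordinate sum $0$. Two non-adjacent colours have at most one common neighbour, as $\Lambda$ has no $4$-cycles. So $i$ and $j$ are adjacent. As $\Lambda$ has no $3$-cycles, $\St(i)\cap\St(j)=\{i,j\}$.
\end{proof}

\begin{proposition}\label{prop:embedding}
Let $G=\pi_1(P_\Lambda)$. Then $G/G^n$ embeds into $B(m,n)$ for every $m\geq 2$.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:ranks} it suffices to check the conditions of Proposition~\ref{prop:criterion}. In \eqref{eq:cell} we have $\delta\in U_i\cap U_j$. So all edges of colour $i$ in this cycle have the same label, and so do all edges of colour $j$. Hence the boundary label of a cell, read from any of its vertices in either direction, is $b^n$ for a word $b$ of length $2$. This gives (1).

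Now let $a$ be nonempty and cyclically reduced, let $a^3$ be readable at $z$, and assume that $z'=z\cdot a\neq z$. Then $a$ is readable both at $z$ and at $z'$. These vertices are both sources if the first letter of $a$ is positive, and both sinks otherwise. So $|a|$ is even and $\beta=z'-z$ is a nonzero element of $A_0$.

The two paths reading $a$ have the same sequence of colours. By Remark~\ref{rem:complex} the second is the translate of the first by $\beta$. Since their labels agree, $\beta\in U_i$ for every colour $i$ occurring in $a$. Consecutive letters of $a$ have different colours, because $a$ is reduced. By Lemma~\ref{lem:stars} exactly two colours $i,j$ occur in $a$, namely those in the support of $\beta$, and they are adjacent.

Thus the path reading $a$ at $z$ runs along the boundary of the $\{i,j\}$-cell through $z$. Hence $a=b^k$ with $b$ as above and $k\geq 1$, and $a^n$ labels the path going $k$ times around this cell. This gives (2).
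\end{proof}

\begin{remark}
If $\Lambda$ is a $5$-cycle, then $P_\Lambda$ is a closed surface of Euler characteristic $2n^4-5n^4+5n^3<0$. So $B(2,n)$ contains the largest quotient of exponent $n$ of a hyperbolic surface group.
\end{remark}

\section{Patterns and types}\label{sec:patterns}

\begin{convention}\label{conv:X}
In this section and the next we fix a group $Q=B(S,n)/\llangle R_1,\dots,R_q\rrangle$ with $S$ finite. We let $X\subseteq Q$ be the ball around $1$, in the word metric of $S$, whose radius is the maximum of $1,|R_1|,\dots,|R_q|$.
\end{convention}

\begin{remark}\label{rem:extend}
Let $H$ be a group of exponent $n$, and let $\theta\colon X\to H$ satisfy $\theta(x)\theta(x')=\theta(xx')$ whenever $x,x',xx'\in X$. Then $\theta$ extends to a homomorphism $Q\to H$. Indeed, $\theta(1)=1$ and $\theta(x\inv)=\theta(x)\inv$. By induction on the length, $\theta$ can be evaluated letter by letter on every word whose length is at most the radius of $X$. In particular, the images of the generators satisfy $R_1,\dots,R_q$.
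\end{remark}

We are going to assign elements of $X$ to the edges of a complex $P_\Lambda$. The assignment on the edges of one colour will be described by the \emph{type} of that colour. In this section we define the types and then choose $\Lambda$.

\subsection{The graph of types}

Let $V=(\Z/n)^8$, with standard basis $e_1,\dots,e_8$. For $u\in V$ of order $n$, a \emph{$u$-line} is a coset of $\langle u\rangle$. Note that $u$ has order $n$ as soon as one of its coordinates is $1$.

\begin{definition}[patterns]\label{def:pattern}
A map $f\colon V\to X$ is a \emph{pattern} if there are $p\in V$, five distinct indices $h,h',k_1,k_2,k_3\in\{1,\dots,8\}$ and elements $x_1,x_2,x_3\in X$ with $x_1x_2x_3=1$ such that $f$ has the constant value $x_r$ on the line
\[
\ell_r=p+e_{k_r}+\langle e_h-e_{h'}\rangle,\qquad r=1,2,3,
\]
and the value $1$ everywhere else. The \emph{support} of $f$ is $\{v\in V\colon f(v)\neq 1\}$.
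\end{definition}

The three lines are disjoint. We allow $x_r=1$, so the constant map $1$ is a pattern. Translates and pointwise inverses of patterns are patterns; for inverses one reverses the numbering of the lines.

\begin{definition}[types]\label{def:type}
A \emph{type} is a pair $(s,f)$, where $s\in V$ and $f$ is a pattern. Two types $(s,f)$ and $(s',f')$ are \emph{adjacent} if $u=s-s'$ has order $n$ and for all $v\in V$ we have
\begin{equation}\label{eq:adjacent}
\prod_{t=0}^{n-1} f'(v+tu)\inv f(v+tu)=1\quad\text{in }Q,
\end{equation}
where the factors are ordered by increasing $t$.
\end{definition}

Replacing $v$ by $v+u$ permutes the factors cyclically. So \eqref{eq:adjacent} says that for each $u$-line a certain cyclic word is trivial. Interchanging the two types replaces this cyclic word by its inverse. Hence adjacency is symmetric, and the types form a finite simple graph $T$.

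\begin{remark}\label{rem:star}
For a type $(s,f)$ put $(s,f)^*=(-s,f^*)$, where $f^*(w)=f(w-s)\inv$. This is an involution on the set of types, and it is an automorphism of $T$. Indeed, the product \eqref{eq:adjacent} for $(s,f)^*$ and $(s',f')^*$ at the point $v+s$ is
\[
f'(v+u)\,f(v)\inv\, f'(v)\,f(v-u)\inv\cdots,
\]
which is again the inverse of the original cyclic word.
\end{remark}

\subsection{Three lemmas on adjacent types}

The first lemma will provide the relations of $Q$.

\begin{lemma}\label{lem:merge}
Let $f$ be as in Definition~\ref{def:pattern}. Let $f'$ be the pattern with the same lines and with the values $x_1,\ x_2x_3,\ 1$. Put $u=e_{k_3}-e_{k_2}$.
\begin{enumerate}
\item If a $u$-line meets $\ell_1\cup\ell_2\cup\ell_3$, then the intersection is either a single point of $\ell_1$, or it consists of two points $w\in\ell_2$ and $w+u\in\ell_3$.
\item For every $s\in V$ the types $(s,f)$ and $(s-u,f')$ are adjacent.
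\end{enumerate}
\end{lemma}

\begin{proof}
Note that $x_2x_3=x_1\inv\in X$, so $f'$ is a pattern. The coordinates with indices $h$ and $k_1$ are constant on a $u$-line. The first of them is injective on each $\ell_r$, and the second separates $\ell_1$ from $\ell_2\cup\ell_3$. Since $\ell_3=\ell_2+u$, this proves (1).

On a $u$-line which misses $\ell_2$ we have $f=f'$. On a $u$-line through $w\in\ell_2$, the product \eqref{eq:adjacent} at $w$ is $(x_2x_3)\inv x_2\cdot x_3=1$. This proves (2).
\end{proof}

The second lemma will allow us to compare edges with the same value at a vertex.

\begin{definition}
Let $v\in V$ and $x\in X\setminus\{1\}$. The graph $T(v,x)$ has as vertices the types $(s,f)$ with $f(v)=x$. Two of them, $(s,f)$ and $(s',f')$, are joined if they are adjacent in $T$ and both $f$ and $f'$ have the value $1$ at all points of $v+\langle s-s'\rangle$ other than $v$.
\end{definition}

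\begin{lemma}\label{lem:connected}
The graph $T(v,x)$ is connected and has more than one vertex.
\end{lemma}

\begin{proof}
For a quadruple $\omega=(h,h',k,k')$ of distinct indices let $f_\omega$ be the pattern with the value $x$ on $v+\langle e_h-e_{h'}\rangle$, the value $x\inv$ on $v-e_k+e_{k'}+\langle e_h-e_{h'}\rangle$, and the value $1$ elsewhere. All types $(s,f_\omega)$ are vertices of $T(v,x)$.

Let $(s,f)$ be any vertex. After renumbering the lines of $f$ cyclically and adding a multiple of $e_h-e_{h'}$ to $p$, we may assume that $v=p+e_{k_1}$ and $x_1=x$. Then the pattern $f'$ of Lemma~\ref{lem:merge} is $f_\omega$ for $\omega=(h,h',k_1,k_2)$, and by that lemma $(s,f)$ is joined to $(s-u,f_\omega)$ in $T(v,x)$. It remains to connect the types $(s,f_\omega)$ with each other.

Let $l$ be an index which does not occur in $\omega$, and let $u\in V$ have $l$-th coordinate $1$. The $l$-th coordinate is constant on the support of $f_\omega$, so
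\begin{equation}\label{eq:once}
\text{every $u$-line meets the support of $f_\omega$ at most once.}
\end{equation}
Since \eqref{eq:adjacent} holds trivially when the two patterns are equal, $(s,f_\omega)$ and $(s-u,f_\omega)$ are joined in $T(v,x)$. The elements $u$ with $l$-th coordinate $1$ generate $V$. Hence for fixed $\omega$ all types $(s,f_\omega)$ lie in one component.

Now let $\omega'$ arise from $\omega$ by replacing one entry $g$ by $l$, and put $u=e_l-e_g$. Let $\sigma$ be the automorphism of $V$ which interchanges $e_g$ and $e_l$ and fixes the other basis vectors. Then for all $w\in V$
\[
f_{\omega'}(v+\sigma w)=f_\omega(v+w)\qquad\text{and}\qquad \sigma w-w\in\langle u\rangle .
\]
By \eqref{eq:once}, a $u$-line therefore either misses both supports, or meets each of them in one point, with the same value. So \eqref{eq:adjacent} holds. On the $u$-line through $v$ both points equal $v$. Thus $(s,f_\omega)$ and $(s-u,f_{\omega'})$ are joined in $T(v,x)$. As there are more than four indices, any two quadruples are connected by a sequence of such replacements.
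\end{proof}

The third lemma will take the place of the conjugation relations in the construction of Rips. Here we use that $Q$ has exponent $n$.

\begin{lemma}\label{lem:lift}
Let $(s,f)$ be a type, let $f(v)=1$, and let $x\in X$. Then $(s,f)$ is adjacent to a type $(s-u,f')$ such that $f$ has the value $1$ on all of $v+\langle u\rangle$,
\[
f'(v)=x,\qquad f'(v+u)=x\inv,
\]
and $f'$ has the value $1$ at the remaining points of $v+\langle u\rangle$.
\end{lemma}

\begin{proof}
We use the notation of Definition~\ref{def:pattern} and put $u=e_h-e_{h'}$. Then $f$ is constant on every $u$-line. Let $l,l',l''$ be the three indices different from $h,h',k_1,k_2,k_3$. All points in the support of $f$ have the same $l$-th coordinate as $p$. Put $d=e_l-e_{l'}$ if $v$ also has this $l$-th coordinate, and $d=e_{l'}-e_{l''}$ otherwise. In both cases $f$ has the value $1$ on $v+\langle d\rangle$, and hence on $\Pi=v+\langle u,d\rangle$.

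Let $f'$ have the value $x$ on $v+\langle d\rangle$, the value $x\inv$ on $v+u+\langle d\rangle$, and the value $1$ elsewhere. This is a pattern, because for $p'=v-e_{h'}$ these two lines are $p'+e_{h'}+\langle d\rangle$ and $p'+e_h+\langle d\rangle$.

A $u$-line contained in $\Pi$ meets each of these two lines once, and on it the product \eqref{eq:adjacent} is $x\inv x=1$. Any other $u$-line is disjoint from $\Pi$. On such a line $f'$ has the value $1$ and $f$ has a constant value $x'$, so the product is $(x')^n=1$.
\end{proof}

\subsection{Removing short cycles}

The graph $T$ may have short cycles, so we replace it by a larger graph which keeps its connectivity properties.

\begin{lemma}\label{lem:girth}
There are a finite simple graph $\Lambda$ without cycles of length $3$ or $4$ and a graph homomorphism $\Lambda\to T$, surjective on vertices, such that the preimage of every edge of $T$, together with its endpoints, is connected.
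\end{lemma}

\begin{proof}
Orient the edges of $T$ and replace each of them by two parallel edges. Number the edges of the resulting loopless multigraph $T'$ by $1,\dots,M$, and choose a prime $\pi>4\cdot 5^M$. The vertices of $\Lambda$ are the pairs $(\xi,\nu)$, where $\xi$ is a type and $\nu\in\Z/\pi$. If the $k$-th edge of $T'$ goes from $\xi$ to $\xi'$, we join $(\xi,\nu)$ to $(\xi',\nu+5^k)$ for all $\nu$. If $k,k'$ are the two copies of an edge of $T$, then $5^k-5^{k'}$ generates $\Z/\pi$. So the preimage of this edge is connected.

Suppose that $\Lambda$ has a cycle of length at most $4$. It projects to a cyclically reduced closed path in $T'$. This path does not traverse any edge in both directions, since it has length at most $4$ and $T'$ has no loops. We obtain $\sum_k m_k5^k\equiv 0 \pmod \pi$ for integers $m_k$ with $1\leq\sum_k|m_k|\leq 4$. By the choice of $\pi$ the sum vanishes in $\Z$. Then the first nonzero $m_k$ is divisible by $5$, a contradiction.
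\end{proof}

\section{The finitely generated kernel}\label{sec:kernel}

Let $\Lambda$ be as in Lemma~\ref{lem:girth}. We write $(s_i,f_i)$ for the type of the colour $i$, that is, for its image in $T$. Put
\[
G=\pi_1(P_\Lambda),\qquad K=G/G^n .
\]

\begin{remark}\label{rem:lambda}
Lemma~\ref{lem:girth} has the following consequences. Every type is the type of some colour. If a type is adjacent to the type of $i$, then it is the type of a neighbour of $i$. The preimage in $\Lambda$ of a connected subgraph of $T$ with more than one vertex is connected.
\end{remark}

\subsection{Values of edges}

Let $\rho\colon A\to V$ be the homomorphism with $\rho(c_i)=s_i$. Since every element of $V$ occurs among the $s_i$, we have $\rho(A_0)=V$.

\begin{definition}[values]
The \emph{value} of the edge $(\alpha,i)$ is $f_i(\rho(\alpha))\in X$, and the value of $(\alpha,i)\inv$ is its inverse. We refer to both $(\alpha,i)$ and $(\alpha,i)\inv$ as \emph{oriented edges}. An edge is \emph{flat} if its value is $1$.
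\end{definition}

\begin{remark}\label{rem:values}
The oriented edge of colour $i$ starting at a vertex $z$ has the value $f_i(\rho(z))$ if $z$ is a source. If $z$ is a sink, it has the value $f_i(\rho(z)-s_i)\inv=f_i^*(\rho(z))$.
\end{remark}

The product of the values along the cycle \eqref{eq:cell} is the product \eqref{eq:adjacent} for the adjacent types $(s_i,f_i)$ and $(s_j,f_j)$ at the point $\rho(\alpha)$, so it is trivial. Since $Q$ has exponent $n$, multiplying values along closed paths defines a homomorphism
\[
\varphi\colon K\longrightarrow Q .
\]

\begin{lemma}\label{lem:flat}
Any two vertices of $P_\Lambda$ are joined by a path of flat edges.
\end{lemma}

\begin{proof}
As $P_\Lambda$ is connected, it suffices to join the endpoints of an edge $(\alpha,i)$. Choose $v\in V$ with $f_i(v)=1$. Choose colours $j,k$ whose patterns are the constant map $1$ and which satisfy $s_j-s_k=v-\rho(\alpha)$. The path starting at $\alpha$ with the colours $j,k,i,j,k$ ends at
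\[
\alpha+c_j-c_k+c_i-c_j+c_k=\alpha+c_i .
\]
Its middle edge has the value $f_i(v)=1$, and all edges of colours $j$ and $k$ are flat.
\end{proof}

We fix a spanning tree consisting of flat edges. Each oriented edge $\varepsilon$ then defines an element $[\varepsilon]\in K$, and $\varphi([\varepsilon])$ is the value of $\varepsilon$. These elements generate $K$. We put
\[
N=\langle\, [\varepsilon]\colon \varepsilon \text{ is flat}\,\rangle\leq\ker\varphi .
\]
Since $P_\Lambda$ is finite, both $K$ and $N$ are finitely generated. Our aim is to show that $N=\ker\varphi$.

\subsection{Normality}

\begin{lemma}\label{lem:vertex}
Let $z$ be a vertex and $x\in X\setminus\{1\}$. There is an oriented edge $\varepsilon$ of value $x$ starting at $z$, and the coset $[\varepsilon]N$ is the same for all such edges.
\end{lemma}

\begin{proof}
Put $v=\rho(z)$, and let $\varepsilon_i$ be the oriented edge of colour $i$ starting at $z$. First let $z$ be a source. Then $\varepsilon_i$ has the value $x$ if and only if $(s_i,f_i)$ is a vertex of $T(v,x)$. By Lemma~\ref{lem:connected} and Remark~\ref{rem:lambda} such colours exist, and it suffices to show that $[\varepsilon_i]N=[\varepsilon_j]N$ when $i,j$ are adjacent in $\Lambda$ and their types are joined in $T(v,x)$.

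Consider the $\{i,j\}$-cell through $z$. The map $\rho$ sends its $n$ sources bijectively onto $v+\langle s_i-s_j\rangle$. By the definition of $T(v,x)$, all edges of the cell at sources other than $z$ are flat. So the boundary of the cell is $\varepsilon_i\gamma\varepsilon_j\inv$ for a path $\gamma$ of flat edges, and $[\varepsilon_j]\in[\varepsilon_i]N$.

If $z$ is a sink, then by Remark~\ref{rem:values} the edge $\varepsilon_i$ has the value $x$ if and only if $(s_i,f_i)^*$ is a vertex of $T(v,x)$. By Remark~\ref{rem:star} the map $i\mapsto(s_i,f_i)^*$ also has the properties stated in Lemma~\ref{lem:girth}. So the same argument applies with this map, and with the sinks of the cell in place of its sources.
\end{proof}

We denote the coset in Lemma~\ref{lem:vertex} by $C(z,x)$.

\begin{lemma}\label{lem:transport}
Let $\varepsilon$ be a flat oriented edge from $z$ to $z'$, and let $x\in X\setminus\{1\}$. Then $[\varepsilon]\,C(z',x)=C(z,x)$.
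\end{lemma}

\begin{proof}
The statements for $\varepsilon$ and $\varepsilon\inv$ are equivalent, so let $\varepsilon=(\alpha,i)$. Apply Lemma~\ref{lem:lift} to $(s_i,f_i)$ and $v=\rho(\alpha)$. By Remark~\ref{rem:lambda} the resulting type $(s_i-u,f')$ is the type of a neighbour $j$ of $i$. Put $\delta=c_i-c_j$, so that $\rho(\delta)=u$.

The cycle \eqref{eq:cell} has the form $\eta\inv\varepsilon\,\eta'\gamma$ with $\eta=(\alpha,j)$ and $\eta'=(\alpha+\delta,j)\inv$, and by Lemma~\ref{lem:lift} the path $\gamma$ consists of flat edges. The edge $\eta$ starts at $z$ and has the value $f'(v)=x$. The edge $\eta'$ starts at $z'$ and has the value $f'(v+u)\inv=x$. Hence
\[
[\varepsilon]\,C(z',x)=[\varepsilon][\eta']N=[\eta]N=C(z,x).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:normal}
The subgroup $N$ is normal in $K$, and the image of $[\varepsilon]$ in $K/N$ depends only on the value of the oriented edge $\varepsilon$.
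\end{corollary}

\begin{proof}
Let $x\in X\setminus\{1\}$. Lemma~\ref{lem:transport}, applied to the edges of the spanning tree, shows that $C(z,x)$ does not depend on $z$. Call this coset $C(x)$. The same lemma, applied to all flat edges, now gives $N\,C(x)=C(x)$. If $\varepsilon$ has the value $x$, then $C(x)=[\varepsilon]N$, and therefore
\[
[\varepsilon]\inv N[\varepsilon]\subseteq N .
\]
This inclusion also holds for flat edges. The elements $[\varepsilon]$ form a generating set of $K$ which is closed under inverses, so $N$ is normal. The image of $[\varepsilon]$ in $K/N$ is trivial if $\varepsilon$ is flat, and it is $C(x)$ if $\varepsilon$ has the value $x\neq 1$.
\end{proof}

\subsection{The quotient}

\begin{proposition}\label{prop:quotient}
The homomorphism $\varphi$ induces an isomorphism $K/N\cong Q$.
\end{proposition}

\begin{proof}
Every $x\in X$ is the value of an oriented edge $\varepsilon$. By Corollary~\ref{cor:normal} we may define $\theta\colon X\to K/N$ by $\theta(x)=[\varepsilon]N$.

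Let $x_2,x_3\in X$ with $x_2x_3\in X$, and put $x_1=(x_2x_3)\inv$. Choose a pattern $f$ with the values $x_1,x_2,x_3$, and let $f'$ and $u$ be as in Lemma~\ref{lem:merge}. By Remark~\ref{rem:lambda} there are adjacent colours $i,j$ of types $(0,f)$ and $(-u,f')$. Choose $\alpha\in A_0$ with $\rho(\alpha)\in\ell_2$, and put $\delta=c_i-c_j$. By Lemma~\ref{lem:merge}(1) the edges $(\alpha,j)$, $(\alpha,i)$ and $(\alpha+\delta,i)$ have the values $x_2x_3$, $x_2$ and $x_3$, and all other edges of the cycle \eqref{eq:cell} are flat. Hence
\[
\theta(x_2x_3)\inv\,\theta(x_2)\,\theta(x_3)=1 .
\]

Since $K/N$ has exponent $n$, Remark~\ref{rem:extend} shows that $\theta$ extends to a homomorphism $Q\to K/N$. It is surjective because the elements $[\varepsilon]$ generate $K$. Its composition with the map $K/N\to Q$ induced by $\varphi$ is the identity on $X$, and so on $Q$. Thus the two maps are mutually inverse isomorphisms.
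\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rips}]
The groups $K$ and $N$ are finitely generated. By Corollary~\ref{cor:normal} and Proposition~\ref{prop:quotient}, $N$ is normal in $K$ and $K/N\cong Q$. By Proposition~\ref{prop:embedding}, $K$ embeds into $B(m,n)$.
\end{proof}

\section{Completion of the proof of Theorem~\ref{thm:main}}\label{sec:completion}

It remains to choose $Q$. We use the following result.

\begin{theorem}[Ol'shanskii \cite{Ol}]\label{thm:olsh}
For all sufficiently large odd $n$ the following hold.
\begin{enumerate}
\item Every finitely generated recursively presented group of exponent $n$ embeds into a group which is finitely presented in $\Bn$.
\item There is a group which is finitely presented in $\Bn$ and has unsolvable word problem.
\end{enumerate}
\end{theorem}

From now on let $m\geq 2$, and let $n\geq 557$ be odd and large enough for Theorem~\ref{thm:olsh}. We first note that we can now describe exactly which groups are quotients of one finitely generated subgroup of $B(m,n)$ by another.

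\begin{corollary}
A finitely generated group of exponent $n$ is recursively presented if and only if it is isomorphic to $K/N$ for finitely generated subgroups $N\trianglelefteq K\leq B(m,n)$.
\end{corollary}

\begin{proof}
Let $K$ and $N$ be given. Since $B(m,n)$ is recursively presented and $N$ is finitely generated, the words in the generators of $K$ which represent elements of $N$ can be enumerated. So $K/N$ is recursively presented.

Conversely, embed the given group into a group $Q$ as in Theorem~\ref{thm:olsh}(1), and write $Q=K_0/N$ by Theorem~\ref{thm:rips}. The preimage $K$ of the given group in $K_0$ is finitely generated, because $N$ and $K/N$ are.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Q$ be as in Theorem~\ref{thm:olsh}(2), with generators $g_1,\dots,g_r$. Let $N\trianglelefteq K\leq B(m,n)$ be given by Theorem~\ref{thm:rips}. Fix words $W_1,\dots,W_r$ in the generators of $B(m,n)$ which represent preimages of $g_1,\dots,g_r$ in $K$. For every word $U$ in $r$ variables we have
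\[
U(g_1,\dots,g_r)=1 \text{ in } Q\quad\text{if and only if}\quad U(W_1,\dots,W_r)\in N .
\]
An algorithm deciding membership in the finitely generated subgroup $N$ would therefore solve the word problem in $Q$. Hence there is no such algorithm.
\end{proof}

\begin{remark}
The distortion of $N$ in $B(m,n)$ is not bounded by any recursive function. Otherwise membership in $N$ could be decided by comparing a given word with finitely many products of generators of $N$, using the solution of the word problem in $B(m,n)$ \cite{Ad}.
\end{remark}

\end{document}
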